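\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\torso}{torso}
\newcommand{\F}{\mathbb F}
\newcommand{\Gh}{\widehat G}

\title{Dynamic Treedepth with Polynomial Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graphs of treedepth at most $d$ can be maintained under edge insertions and
deletions in time that does not depend on their size. The best such bound has
been $2^{O(d^2)}$ per update. We show that the dependence on $d$ becomes
polynomial if the decomposition is allowed to be approximate: a Las Vegas data
structure maintains an elimination forest of height $O(d^4)$ in expected
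amortized time $d^{O(1)}$. As a consequence, we can maintain whether an
arbitrary undirected graph has a path on $k$ vertices, correctly with high
probability, in expected amortized time $2^k k^{O(1)}$. The best bound
independent of the size of the graph was $2^{O(k^2)}$, and $2^{o(k)}$ is
impossible under the randomized Exponential Time Hypothesis.
\end{abstract}

\section{Introduction}

A dynamic graph algorithm keeps track of some property of an $n$-vertex graph
while edges are inserted and deleted. Even for connectivity, this requires
$\Omega(\log n)$ time per operation~\cite{PD}. The hard instances consist of
long paths, however, and for graphs without long paths one can hope for update
times that do not grow with $n$ at all.

The parameter that describes such graphs is \emph{treedepth}. An
\emph{elimination forest} of a graph $G$ is a rooted forest on the vertices of
$G$ in which the endpoints of every edge are an ancestor and a descendant. Its
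height is the largest number of vertices on a path from a root to a leaf, and
the treedepth $\td(G)$ is the least possible height. A graph with no path on $k$
vertices has treedepth less than $k$, since any depth-first search forest is an
elimination forest.

Dvo\v r\'ak, Kupec and T\r uma~\cite{DKT} showed that an elimination forest of a
graph of treedepth at most $d$ can be maintained in time depending only on $d$,
with a non-elementary dependence. Chen et al.~\cite{Chen} reduced this to
$2^{O(d^2)}$. They used the result to maintain whether a graph has a path on $k$
vertices in amortized time $2^{O(k^2)}$. Their forest has optimal height, and
their bound matches the dependence on $d$ of the static algorithm of Reidl et
al.~\cite{RRSS}. As computing treedepth is NP-hard~\cite{Pothen}, polynomial
dependence on $d$ calls for approximation. To our knowledge, it was open whether
height $d^{O(1)}$ can be maintained in time $d^{O(1)}$, or even in time
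$2^{O(d)}$.

We answer this question by maintaining height $O(d^4)$ in time $d^{O(1)}$ per
update (Theorem~\ref{thm:main}). No promise about the input is needed: whenever
the data structure does not offer a forest, it has established that the
treedepth exceeds $d$. The algorithm has a single balancing rule. If the highest
vertices of some subtree form a long path, it finds a small separator of that
path and lifts the separator to the top of the subtree. The separator may lie
deep in the subtree, so most of the work goes into finding it while inspecting
only $d^{O(1)}$ vertices.

The forest also maintains Gaussian elimination on any matrix whose nonzero
pattern is the graph. We use this both to find the separators and to detect
paths on $k$ vertices in time $2^k k^{O(1)}$ per update
(Theorem~\ref{thm:path}). The exponential factor is that of Williams' static
algorithm~\cite{Williams}.

There is a price compared with~\cite{Chen}, whose forest is optimal and is
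maintained deterministically in worst-case time. Our time bounds are amortized
and hold in expectation, although the forest is always correct and the updates
may depend on earlier answers. Our height is also larger than the
$O(d^2\log^{3/2}d)$ that is attainable statically in polynomial time~\cite{CNP}.
We have not tried to optimize the exponent in the update time.

\textbf{Related work.}
For graphs of treewidth at most $t$, Korhonen et al.~\cite{KMNPS} maintain a
tree decomposition of width $O(t)$ in time $n^{o(1)}$ for each fixed $t$, and
Korhonen~\cite{Korhonen} does so in amortized time $2^{O(t)}\log n$. Goranci et
al.~\cite{GRST} approximate the treewidth of bounded-degree graphs within a
factor $n^{o(1)}$ in time $n^{o(1)}$. Alman, Mnich and Vassilevska
Williams~\cite{AMV} maintain paths on $k$ vertices in time
$k!\,2^{O(k)}\log^{O(1)}n$. All these bounds grow with $n$. Alman and
Hirsch~\cite{AH} use algebraic path detection in sensitivity oracles, where a
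bounded number of changes is applied to a fixed graph.

Paying for the repair of a long root path out of a potential is the method of
splay trees~\cite{ST}. It has been carried over to search trees on
trees~\cite{BK}, top trees~\cite{HRR} and tree decompositions~\cite{Korhonen},
each time by showing that a long enough stretch of a root path admits a legal
and useful change. Lemmas~\ref{lem:separate} and~\ref{lem:lift} play that part
here. A potential based on heights appears in~\cite{KMNPS}.

We also borrow several static techniques. Searching for a separator by cutting a
spanning tree into pieces follows Fomin et al.~\cite{FLSPW}. The relation
between ranks and disjoint paths goes back to the representation of
gammoids~\cite{Mason,IP}, and the rank test for closest cuts is used by Kratsch
and Wahlstr\"om~\cite{KW}. Redoing only the top of an elimination is familiar
from sparse matrix computations~\cite{Liu,iSAM}. Finally, we postpone insertions
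as in~\cite{EGIS,Chen}.

\textbf{Overview of paper.}
Section~\ref{sec:overview} states the main theorem and describes what is stored.
Section~\ref{sec:thin} shows how to recognize unbalanced subtrees, and
Section~\ref{sec:rebuild} how to change the top of the forest.
Section~\ref{sec:cut} finds small vertex cuts, which Section~\ref{sec:separate}
turns into separators. Section~\ref{sec:lift} analyzes the balancing step, and
Section~\ref{sec:external} assembles the updates. Section~\ref{sec:path} treats
long paths.

\section{Overview of the data structure}\label{sec:overview}

The input is a simple undirected graph $\Gh$ on a fixed set $V$ of $n\ge2$
vertices, and an integer $1\le d\le n$. We use a word RAM with
$\Theta(\log n)$-bit words, and a field $\F$ of characteristic two whose size is
a sufficiently large polynomial in $n$. Lookup tables of size $O(n)$ give
arithmetic in $\F$ in constant time. We call a set \emph{small} if its size is
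$d^{O(1)}$.

\subsection{External operations}

\begin{description}
\item[init$(n,d)$:] Creates the data structure for the graph with no edges.
\item[insert$(u,v)$:] Adds the edge $uv$ to $\Gh$ and returns a handle to it.
\item[delete$(e)$:] Removes the edge with handle $e$ from $\Gh$.
\item[status$()$:] Returns \texttt{ok} or \texttt{large}. It may return
  \texttt{large} only if $\td(\Gh)>d$.
\item[parent$(v)$:] Available when the status is \texttt{ok}. Returns the parent
  of $v$, or null for a root, in an elimination forest of $\Gh$ of height less
  than $384d^4$. The forest changes only during updates.
\end{description}

\begin{theorem}\label{thm:main}
There is a randomized data structure that supports these operations and always
answers correctly. Initialization and any $q$ further operations take expected
total time $(n+q)\,d^{O(1)}$, even if each operation is chosen after seeing the
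earlier answers.
\end{theorem}

The trees of our forest are the connected components of the graph. In
particular, connectivity in graphs of treedepth at most $d$ can be maintained
within the same bound.

\subsection{Structure}

The forest belongs to a spanning subgraph $G$ of $\Gh$. The other edges of $\Gh$
are \emph{waiting}, and there are none when the status is \texttt{ok}.

Every vertex counts as its own ancestor and descendant. Let $D(v)$ be the set of
descendants of $v$. A \emph{chain} is a set of vertices that are pairwise
related by ancestry, and the \emph{height} $h(v)$ is the size of a largest chain
in $D(v)$. We only use elimination forests in which every $G[D(v)]$ is
connected.

Such forests are conveniently described by linear orders on $V$; see~\cite{Liu}.
Given an order, let $D(v)$ be the component containing $v$ in the subgraph
induced by $v$ and all earlier vertices. These sets are the subtrees of an
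elimination forest, the \emph{forest of the order}. An order \emph{fits} a forest
if every vertex precedes its proper ancestors. In that case the forest of the
order is the given forest, because $D(v)$ is connected and all its outside
neighbors come after $v$.

The \emph{boundary} $\partial(v)$ is the set of vertices outside $D(v)$ with a
neighbor in $D(v)$. If $w\in\partial(u)$, we call the unordered pair $uw$ a
\emph{fill edge}. A vertex $z$ \emph{supports} a pair of distinct vertices if
both are in $\partial(z)$.

A \emph{prefix} is a set of vertices closed under taking ancestors, and the
\emph{closure} of a set is the least prefix containing it. For a prefix $Z$, the
graph $\torso(Z)$ has vertex set $Z$. Two vertices are adjacent in it if they
are adjacent in $G$ or have a supporter outside $Z$.

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}
\item[(a)] The set $\partial(v)$ consists of proper ancestors of $v$. If $v$ has
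  a parent, it is the element of $\partial(v)$ of least height.
\item[(b)] A pair is a fill edge if and only if it is an edge of $G$ or has a
  supporter.
\item[(c)] If $y$ supports $uw$, then so does every ancestor of $y$ that is a
  proper descendant of both $u$ and $w$.
\item[(d)] Let $Z$ be a prefix and $Y\subseteq Z$. Two vertices of
  $Z\setminus Y$ are connected in $G-Y$ if and only if they are connected in
  $\torso(Z)-Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every edge leaving $D(v)$ goes to a proper ancestor of $v$. If $p$ is the parent
of $v$, then one of these edges goes to $p$, since $G[D(p)]$ is connected. This
is (a). Part (c) holds because such an ancestor's subtree contains $D(y)$ and
contains neither $u$ nor $w$.

For (b), suppose $w\in\partial(u)$. Then $w$ is adjacent to $u$ or to $D(c)$ for
a child $c$ of $u$, and in the latter case $c$ supports $uw$ by (a). Conversely,
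edges of $G$ are fill edges. If $z$ supports $uw$, then both are ancestors of
$z$, say with $u$ the lower one, and $w$ has a neighbor in $D(z)\subseteq D(u)$.

The components of $G-Z$ are the sets $D(z)$ for the topmost vertices
$z\notin Z$. By (c), a pair in $Z$ has a supporter outside $Z$ exactly when both
vertices have a neighbor in the same such component. This gives (d).
\end{proof}

\subsection{Height invariant}

Throughout the paper,
\[
  g=32d^2,\qquad m=12dg,\qquad H=dm=384d^4 .
\]
A vertex of height $i>1$ has a child of height $i-1$. So if $h(v)\ge m$, at
least $m$ vertices of $D(v)$ have height greater than $h(v)-m$. We call $v$
\emph{thin} if $h(v)\ge m$ and there are exactly $m$ such vertices. They then
form a downward path from $v$, the \emph{stem} of $v$.

Thin vertices are what we repair. The \emph{height invariant} says that all
heights are at most $H$, and that every thin vertex is on a stack called
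\texttt{unchecked}.

\subsection{Internal operations}

\begin{description}
\item[stem$(v)$] returns the stem of $v$, or null if $v$ is not thin.
\item[rebuild$(Z,e)$] gives a prefix $Z$ a new order, and optionally adds or
  removes an edge $e$ inside $Z$. Every change to the forest goes through this
  operation.
\item[small\_cut$(A,B)$] finds at most $d$ vertices that separate $A$ from $B$,
  if there are any such vertices.
\item[separate$(P)$] finds a set whose removal splits a stem $P$, and that is
  tiny compared with the part split off. It can fail only if $\td(G)>d$.
\item[lift$(X,v)$] moves a set $X\subseteq D(v)$ to the top of the subtree
  $D(v)$.
\end{description}

\subsection{Data structure}

We store the following.
\begin{itemize}
\item For each vertex $v$, the height $h(v)$ and the set $\partial(v)$.
\item For each fill edge, a record kept at its lower endpoint. It holds an
  \emph{edge bit}, which says whether the pair is an edge of $G$, and a doubly
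  linked list of the supporters of the pair.
\item For each vertex $u$ and each $i\le H$, a doubly linked list
  $\mathtt{below}(u,i)$ of the vertices $y$ with $u\in\partial(y)$ and $h(y)=i$.
\item For each vertex, pointers to its $O(H^2)$ occurrences in these lists.
\item The number of vertices of height $H$, the stack \texttt{unchecked}, and a
  doubly linked list of waiting edges.
\end{itemize}
Parent pointers are not stored, because one update can change the parents of
very many vertices. Instead, Lemma~\ref{lem:basic}(a) gives a parent in $O(H)$
time. The closure $Z$ of a small set is therefore small and can be found in time
$d^{O(1)}$. So can $\torso(Z)$, as it suffices to read the first $|Z|+1$ entries
of each supporter list.

\subsection{User data}\label{sec:userdata}

A matrix can be attached to the forest. Let $\top$ be an extra index, and let
$M$ be a matrix over a commutative ring, indexed by $V\cup\{\top\}$. We require
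$M_{uw}=0$ whenever $u,w\in V$ are distinct and not adjacent in $G$. Entries
change only when an edge $uw$ enters or leaves $G$, and then only $M_{uw}$ and
$M_{wu}$ change. Define, from the leaves upwards,
\begin{equation}\label{eq:S}
  S(u,w)=M_{uw}-\sum_{z\in V}t_z(u,w),\qquad
  t_z(u,w)=S(u,z)\,S(z,z)^{-1}S(z,w),
\end{equation}
where the formula for $t_z$ applies if $u,w\in\partial(z)\cup\{\top\}$, and
$t_z(u,w)=0$ otherwise. This makes sense as long as the \emph{pivots} $S(z,z)$,
$z\in V$, are invertible. By Lemma~\ref{lem:basic}(b), $S(u,w)$ is zero unless
$u=w$, or $uw$ is a fill edge, or one of the indices is $\top$. We store the
values in these three cases.

\section{Detecting thin vertices}\label{sec:thin}

\begin{verbatim}
fn stem(v) {
    if h(v) < m { return null }
    P = [v]
    while |P| < m {
        p = last element of P
        append any element of below(p, h(p)-1) to P
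    }
    for p in P, for i from h(v)-m+1 to h(v) {
        if below(p, i) has an element outside P { return null }
    }
    return P
}
\end{verbatim}
The list $\mathtt{below}(p,i)$ contains only descendants of $p$, and it contains
all children of $p$ of height $i$. Thus $P$ is a downward path, and an element
found by the last loop shows that $v$ is not thin. Conversely, suppose some
vertex of $D(v)\setminus P$ has height greater than $h(v)-m$. A topmost one has
its parent in $P$, so the loop returns null. The heights in $P$ are distinct, so
two entries of each list suffice, and the time is $d^{O(1)}$.

\begin{lemma}\label{lem:height}
If no vertex is thin and some vertex has height $H$, then $\td(G)>d$.
\end{lemma}
\begin{proof}
We show by induction on $h=h(v)$ that
\[
  \td(G[D(v)])\ge 1+\left\lfloor\frac{h-1}{m-1}\right\rfloor .
\]
This is trivial for $h<m$. Otherwise more than $m$ vertices of $D(v)$ have
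heights in $\{h-m+1,\dots,h\}$, so two of them have the same height. Their
subtrees are disjoint, and by induction each induces a graph of treedepth at
least $\lfloor(h-1)/(m-1)\rfloor$. An elimination forest of the connected graph
$G[D(v)]$ has a single root, which misses one of the two subtrees. This proves
the inequality. For $h=dm$, its right-hand side is at least $d+1$.
\end{proof}

\section{Rebuilding a prefix}\label{sec:rebuild}

The argument $Z$ of \texttt{rebuild} is a prefix, listed in some order. The new
forest is the forest of the order that starts with $V\setminus Z$ by increasing
old height and continues with this list. Listing $Z$ by increasing height would
fit the old forest. If $e$ is not null, it is a pair of vertices of $Z$ that is
added to or removed from $G$.

\begin{verbatim}
fn rebuild(Z, e) {
    for z in Z { remove z from all supporter lists and below lists }
    set aside the records kept at vertices of Z
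    if e is not null { toggle the edge bit of e }
    for z in Z, in the given order {
        boundary(z) = all w after z in Z such that zw has its
                      edge bit set or a nonempty supporter list
        keep the records of these pairs at z
        h(z) = 1 + (largest i with below(z, i) nonempty, or 0)
        for w in boundary(z) { add z to below(w, h(z)) }
        for each pair uw in boundary(z) { add z to the supporters of uw }
        push z on unchecked
    }
}
\end{verbatim}
Missing records are created empty, and unused ones are discarded at the end. A
record moves together with its supporter list in constant time.

\begin{lemma}\label{lem:rebuild}
Suppose that $Z$ is small and the new forest has height at most $H$. Then
\texttt{rebuild} produces its representation in time $d^{O(1)}$ and preserves
the height invariant.
\end{lemma}
\begin{proof}
For $y\notin Z$, neither the earlier vertices nor the edges incident to them or
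to $y$ change. So the subtree, boundary and height of $y$ are unchanged, and so
is whether $y$ is thin. All vertices of $Z$ are pushed on the stack.

When the loop reaches $z$, assume inductively that the lists hold exactly the
entries of the earlier vertices in the new forest. These include all proper
descendants of $z$. By Lemma~\ref{lem:basic}(b), $\partial(z)$ is computed
correctly. The lists $\mathtt{below}(z,\cdot)$ hold all children of $z$ and only
proper descendants, so $h(z)$ is correct too. The entries of $z$ are then added,
which continues the induction. The work is polynomial in $|Z|$ and $H$.
\end{proof}

\subsection{Updating the user data}

We write $M[A,B]$ for the submatrix with rows $A$ and columns $B$, and put
$M_V=M[V,V]$.

\begin{lemma}\label{lem:matrix}
All pivots are invertible if and only if $\det M[D(v),D(v)]$ is invertible for
every $v$. In that case $M_V$ is invertible, and the following hold.
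\begin{enumerate}
\item[(a)] $S(\top,\top)=M_{\top\top}-M[\top,V]\,M_V^{-1}M[V,\top]$.
\item[(b)] Over a field, any submatrix of $M_V^{-1}$ with small sets of rows and
  columns can be computed with $d^{O(1)}$ operations.
\item[(c)] When a small prefix is rebuilt, $d^{O(1)}$ ring operations suffice to
  update $S$ or to find a new pivot that is not invertible. Computing $S$ from
  scratch takes $n\,d^{O(1)}$ operations.
\end{enumerate}
\end{lemma}
\begin{proof}
Run Gaussian elimination on the diagonal positions of $V$, in any order that
fits the forest. We claim that eliminating $z$ subtracts $t_z$ from the
remaining matrix. Suppose this holds for the earlier vertices. Only proper
descendants of $z$ contribute to its row and column in~\eqref{eq:S}, and they
have all been eliminated. Thus the remaining row and column of $z$ agree with
$S$. They vanish outside $\{z,\top\}\cup\partial(z)$, and the claim follows.

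Starting the order with $D(v)$ shows that $\det M[D(v),D(v)]$ is the product of
the pivots in $D(v)$. Induction on the height gives the first statement, and
eliminating all of $V$ gives (a).

For a prefix $Z$, eliminating $V\setminus Z$ leaves the Schur complement
\[
  M^Z(u,w)=S(u,w)+\sum_{z\in Z}t_z(u,w),\qquad u,w\in Z\cup\{\top\}.
\]
It is obtained from the stored values with $O(|Z|^3)$ operations. The inverse of
$M^Z[Z,Z]$ is $M_V^{-1}[Z,Z]$, which gives (b).

For (c), a rebuild does not affect $S(u,z)$ or $S(z,u)$ when $z\notin Z$. We
compute $M^Z$ beforehand, apply the change in the two entries of $e$, and
eliminate $Z$ in its new order. From scratch, each vertex updates $O(H^2)$
values.
\end{proof}

\section{Finding small cuts}\label{sec:cut}

For $A,B\subseteq V$, let $\kappa(A,B)$ be the largest number of vertex-disjoint
paths from $A$ to $B$ in $G$. A path may consist of a single vertex. An
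\emph{$A$--$B$ cut} is a set of vertices that meets every path from $A$ to $B$,
and it may contain vertices of $A\cup B$. By Menger's theorem, the least size of
a cut is $\kappa(A,B)$.

We attach a matrix $M$ over $\F$ to the forest. It has independent uniformly
random entries on the diagonal of $M_V$ and in both positions of each edge of
$G$, and zeros elsewhere. An edge gets fresh entries when it enters $G$. Let
$\mathtt{rank}(A,B)$ be the rank of $M_V^{-1}[A,B]$.

\begin{lemma}\label{lem:rank}
Fix $G$, the forest, and $A,B\subseteq V$. The probability that some pivot
vanishes is at most $n^2/|\F|$. If none does, then
$\mathtt{rank}(A,B)\le\kappa(A,B)$. The probability that no pivot vanishes and
the inequality is strict is at most $n/|\F|$.
\end{lemma}
\begin{proof}
A nonzero polynomial of degree at most $n$ vanishes at a random point with
probability at most $n/|\F|$~\cite{Schwartz}. Each $\det M[D(v),D(v)]$ is such a
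polynomial in the entries, so the first claim follows from
Lemma~\ref{lem:matrix}.

For $A'\subseteq A$ and $B'\subseteq B$ of equal size, Jacobi's identity says
\[
  \det M_V^{-1}[A',B']=\pm\det M[V\setminus B',V\setminus A']\,/\det M_V .
\]
The numerator has one monomial for each bijection
$\pi\colon V\setminus B'\to V\setminus A'$ that sends every vertex to itself or
to a neighbor, and these monomials are distinct. Iterating such a $\pi$ from the
vertices of $A'$ gives $|A'|$ disjoint paths to $B'$. Conversely, such paths
define a $\pi$ that advances along the paths and fixes all other vertices. So
the numerator is a nonzero polynomial exactly when $\kappa(A',B')=|A'|$. Both
remaining claims follow.
\end{proof}

Ranks give the size of a cut, but we need its vertices. Call a vertex $z$
\emph{near} if $\mathtt{rank}(A,B\cup\{z\})>\mathtt{rank}(A,B)$. No vertex of
$B$ is near. We locate an edge from a near vertex to one that is not near by
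bisecting fill edges.

\begin{verbatim}
fn small_cut(A, B) {
    if rank(A, B) > d { return null }
    X = empty set
    loop {
        Z = closure of the union of A, B and X
        path = a path from A to B in torso(Z) - X
        if there is no such path { return X }
        if |X| == d { abort }
        w = first vertex of path that is not near
        if w has a predecessor u on path {
            while uw is not an edge of G {
                z = a supporter of uw outside Z
                if z is near { u = z } else { w = z }
            }
        }
        add w to X
    }
}
\end{verbatim}

\begin{lemma}\label{lem:cut}
For small $A$ and $B$, and with all pivots invertible, \texttt{small\_cut} takes
time $d^{O(1)}$. If it returns null, then $\kappa(A,B)>d$. If it returns a set,
that set is an $A$--$B$ cut of size at most $d$. It does not abort if every rank
it computes equals the corresponding value of $\kappa$.
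\end{lemma}
\begin{proof}
In the inner loop, $uw$ starts as an edge of $\torso(Z)$, so the first supporter
exists. After a replacement, $uw$ is a fill edge with lower endpoint $z$. If it
is not an edge of $G$, it has a supporter by Lemma~\ref{lem:basic}(b). That
supporter is a proper descendant of $z$, so it also lies outside $Z$. The loop
therefore ends within $H$ iterations.

The final $w$ lies on the path or outside $Z$, so it is not yet in $X$. There
are thus at most $d+1$ outer iterations, and the time bound follows from
Lemma~\ref{lem:matrix}(b). The returned values are correct by
Lemmas~\ref{lem:rank} and~\ref{lem:basic}(d).

For a cut $C$, let $R(C)$ be the set of vertices reachable from $A\setminus C$
in $G-C$. It is standard that some minimum $A$--$B$ cut $C_0$ satisfies
$R(C_0)\subseteq R(C)$ for every minimum cut $C$~\cite{FF}. By Menger's theorem,
$\kappa(A,B\cup\{z\})=\kappa(A,B)$ if and only if $z\notin R(C)$ for some minimum
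cut $C$. So with exact ranks, a tested vertex is near if and only if it is in
$R(C_0)$.

Each vertex added to $X$ is then outside $R(C_0)$, and it is either in $A$ or
adjacent to $R(C_0)$. Hence it belongs to $C_0$. Since $|C_0|\le d$, reaching
$|X|=d$ implies $X=C_0$, and the function returns before it can abort.
\end{proof}

\subsection{Recovering from bad random choices}

Call each invocation of \texttt{rebuild} or \texttt{small\_cut} a
\emph{request}. We divide time into \emph{phases}. A phase begins by redrawing
all random entries of $M$ and computing $S$ from scratch. It ends when a pivot
vanishes, when \texttt{small\_cut} aborts, or when $n$ requests have been
completed. A rebuild always completes its changes to the forest, as they do not
depend on $M$. An aborted \texttt{small\_cut} starts over in the next phase. All
choices other than the entries of $M$ are made deterministically.

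\begin{lemma}\label{lem:phases}
Any adaptively chosen sequence of at most $r$ requests on small sets takes
expected time $(n+r)\,d^{O(1)}$.
\end{lemma}
\begin{proof}
Condition on everything that precedes a phase, and on any private randomness of
the user. Consider the \emph{ideal} continuation, in which each rank is replaced
by $\kappa$ and pivots are ignored. It does not depend on the entries drawn
during the phase. The real run agrees with it until a pivot vanishes or a rank
is wrong.

The next $n$ ideal requests involve at most $n+1$ forests and $n\,d^{O(1)}$
ranks. As $d\le n$, Lemma~\ref{lem:rank} and a union bound show that none of
these goes wrong with probability at least $1/2$, if $|\F|$ is a large enough
polynomial. In that case, by Lemma~\ref{lem:cut}, the phase completes $n$
requests or finishes the sequence.

At most $r/n+1$ phases can do this, so the expected number of phases is at most
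$2(r/n+1)$. Each phase costs $n\,d^{O(1)}$.
\end{proof}

From here on, we treat \texttt{small\_cut} as an operation that always returns.

\section{Separating a stem}\label{sec:separate}

Let $P$ be a stem, and call its $m$ vertices \emph{terminals}. A set
$X\subseteq V$ is \emph{good} for $P$ if there is a $\gamma$ with
$g\le\gamma\le m$ such that
\[
  |X|\le\frac{\gamma}{8d}
  \quad\text{and}\quad
  \text{every component of $G-X$ has at most $m-\gamma$ terminals.}
\]
Trying all ways of splitting $P$ into two sides would take exponential time. As
in~\cite{FLSPW}, we instead collect the terminals into a few connected groups
and try pairs of groups.

\subsection{Grouping the terminals}

A tree in $G$ that connects the terminals may have exponentially many vertices
in $d$. We only expand the places where it branches.

\begin{lemma}\label{lem:groups}
Let $Y$ be small, and let $Q$ be the set of terminals in one component of $G-Y$,
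with $|Q|\ge g$. In time $d^{O(1)}$ we can find disjoint \emph{groups}
$A_1,\dots,A_s\subseteq Q$ and \emph{hubs} $c_1,\dots,c_s\in V\setminus Y$, not
necessarily distinct, such that:
\begin{enumerate}
\item[(a)] $g\le|A_i|<2g$, and fewer than $g$ vertices of $Q$ are in no group;
\item[(b)] there are pairwise disjoint sets $U_1,\dots,U_s\subseteq V$ such that
  $G[U_i\cup\{c_i\}]$ is connected and contains $A_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{skeleton} is a tree whose nodes are either single vertices or
\emph{bundles}. A bundle is a set $D(z)$, represented by $z$. We require that:
\begin{itemize}
\item the nodes are pairwise disjoint and avoid $Y$;
\item adjacent nodes are joined by an edge of $G$ and are not both bundles;
\item all vertices of $Q$ are single nodes, and all leaves are in $Q$.
\end{itemize}

To get a first skeleton, let $Z$ be the closure of $P\cup Y$. By
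Lemma~\ref{lem:basic}(d), $Q$ is connected in $\torso(Z)-Y$. For each edge $uw$
of this graph that is not in $G$, take a supporter outside $Z$ and let $z$ be its
topmost ancestor outside $Z$. Replace $uw$ by a path from $u$ to $w$ through the
bundle $D(z)$, which is allowed by Lemma~\ref{lem:basic}(c). Identify equal
bundles, and take a minimal subtree containing $Q$.

A bundle $D(z)$ of degree at least three is \emph{opened} as follows. Replace it
by the single vertex $z$. Each former neighbor $u$ lies in $\partial(z)$. If
$uz$ is an edge of $G$, join $u$ to $z$. Otherwise, walk up from a supporter of
$uz$ to a child $y$ of $z$. This child supports $uz$, and we join both $u$ and
$z$ to the bundle $D(y)$. Each such bundle, and its edge to $z$, is created only
once. If $z$ ends up as a leaf, all former neighbors went to the same bundle,
and we delete $z$. The result is a skeleton, and the degrees of the other old
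nodes are unchanged.

In one round, open all bundles of degree at least three. New bundles have
smaller height than the bundle they came from, so after at most $H$ rounds every
bundle has degree two. In a tree with at most $m$ leaves, the nodes of degree at
least three have total degree at most $3m$. Each round therefore adds at most
$3m$ nodes, and the total time is $d^{O(1)}$.

Root the skeleton at a terminal. While at least $g$ terminals are in no group,
take a lowest node $c$ whose subtree has at least $g$ of them. This is not a
bundle, since a bundle has at most one child and contains no terminal. Consider
as items the subtrees of the children of $c$, and also $c$ itself if it is an
ungrouped terminal. Each item has fewer than $g$ ungrouped terminals. Choose
items until their total reaches $g$, and let these terminals be the next group
$A_i$, with hub $c_i=c$. Let $U_i$ be the union of the nodes in the chosen
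subtrees, and remove these subtrees from the skeleton. The sets $U_i$ need not
be listed. Properties (a) and (b) hold by construction.
\end{proof}

\subsection{The separator search}

\begin{verbatim}
fn separate(P) {
    Y = empty set
    for round from 0 to d {
        Q = largest set of terminals in one component of G - Y
        if |Q| <= 3m/4 { return Y }
        if round == d { return null }
        compute groups and hubs for Y and Q
        for each pair of distinct groups A, B {
            X = small_cut(A, B)
            if X is not null { return X }
        }
        add all hubs to Y
    }
}
\end{verbatim}

\begin{lemma}\label{lem:separate}
The function \texttt{separate} makes $d^{O(1)}$ requests and does $d^{O(1)}$
other work. Any set it returns is good for $P$. If it returns null, then
$\td(G)>d$.
\end{lemma}
\begin{proof}
A round has at most $m/g=12d$ groups, so $|Y|\le12d^2$ throughout. The set $Q$
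is found with Lemma~\ref{lem:basic}(d), and the bounds on the work follow.

If $Y$ is returned, it is good with $\gamma=m/4=96d^3$. If a cut $X$ is
returned, each component of $G-X$ misses all of $A$ or all of $B$. Since
$|X|\le d$, it is good with $\gamma=g$.

Now suppose $\td(G)\le d$. In an elimination forest of height at most $d$, take
a lowest vertex whose subtree has more than $m/2$ terminals, and let $X^*$ be
its set of ancestors. Then $|X^*|\le d$, and each component of $G-X^*$ has at
most $m/2$ terminals.

Consider a round that computes groups, and suppose that no hub is in $X^*$. The
set $X^*$ meets at most $d$ of the sets $U_i$. Each of the other groups lies
within one component of $G-X^*$. Together, these other groups have more than
\[
  \tfrac34m-g-2dg\ \ge\ 9dg-3dg\ =\ \tfrac12m
\]
terminals, so two of them lie in different components. For this pair, $X^*$ is a
cut of size at most $d$, and the round returns a set.

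Hence every round that does not return adds a new vertex of $X^*$ to $Y$. After
at most $d$ such rounds we have $X^*\subseteq Y$. Then $|Q|\le m/2$, and $Y$ is
returned.
\end{proof}

\section{Lifting}\label{sec:lift}

The amortized analysis uses the potential
\[
  \Phi=\sum_{v\in V}\bigl(h(v)-1\bigr),
\]
which is nonnegative and starts at zero. For a nonempty set $X\subseteq D(v)$,
the balancing step is the following.

\begin{verbatim}
fn lift(X, v) {
    Z = closure of X, by increasing height
    move the elements of X to just before the proper ancestors of v in Z
    rebuild(Z, null)
}
\end{verbatim}
If $v$ is a root, $X$ is moved to the end of the list.

\begin{lemma}\label{lem:lift}
Let $v$ be thin with stem $P$, let $X'$ be good for $P$, and let
$X=X'\cap D(v)$. Then $X$ is nonempty, and $\mathtt{lift}(X,v)$ does not
increase the height of the forest. It decreases $\Phi$ by at least $H$.
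\end{lemma}
\begin{proof}
Let $\gamma$ be as in the definition of a good set. Then $|X|\le\gamma/(8d)$, and
each component of $G[D(v)]-X$ has at most $m-\gamma$ terminals. We call these
components \emph{parts}. Since $G[D(v)]$ is connected and contains $P$, the set
$X$ is nonempty. Write $D'$ and $h'$ for subtrees and heights after the lift,
and put $b=h(v)-m$. As $v$ is thin, an old chain in $D(v)\setminus P$ has at
most $b$ vertices.

The sets $D(y)$ for $y\notin D(v)$ do not change. The last vertex of $X$ takes
the old position of $v$ in the order, so its new subtree is $D(v)$. For
$y\in D(v)\setminus X$, the set of earlier vertices loses the elements of $X$
and gains nothing. Thus $D'(y)\subseteq D(y)\setminus X$. It follows that every
new chain in $D(v)\setminus X$ is an old chain and lies in a single part. In
particular, $h'(y)\le h(y)$ for $y\in D(v)\setminus X$.

A new chain in $D(v)$ therefore has at most $|X|+(m-\gamma)+b<h(v)$ vertices.
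So the subtree on $D(v)$ gets lower, and no vertex outside it gains height.

We next bound the drop on the stem. For $p\in P\setminus X$, the old height
$h(p)$ equals $b$ plus the number of terminals in $D(p)$. The new height $h'(p)$
is at most $b$ plus the number of those terminals that are in the same part as
$p$. The total drop on $P\setminus X$ is thus at least the number of pairs of
terminals in different parts. There are at least $7m/8$ terminals outside $X$.
Each is in a different part from at least $\gamma-|X|\ge7\gamma/8$ of the
others, so the number of pairs is at least
\[
  \frac12\cdot\frac{7m}{8}\cdot\frac{7\gamma}{8}\ \ge\ \frac{3m\gamma}{8}.
\]
Only vertices of $X$ can gain height, and together they gain at most
$|X|H\le m\gamma/8$. Hence $\Phi$ decreases by at least
$m\gamma/4\ge mg/4\ge H$.
\end{proof}

\section{External operations on the forest}\label{sec:external}

\subsection{Repair}

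Both updates end with the following loop. It removes thin vertices, and admits a
waiting edge whenever there is room for it.

\begin{verbatim}
fn repair() {
    loop {
        if unchecked is not empty {
            v = top of unchecked
            P = stem(v)
            if P is null { pop unchecked; continue }
            X = separate(P)
            if X is null { return large }
            lift(the descendants of v in X, v)
        } else if some vertex has height H {
            return large
        } else if some edge uv is waiting {
            remove uv from the waiting list
            Z = closure of {u, v}, by increasing height
            move v to the end of Z
            rebuild(Z, uv)
        } else {
            return ok
        }
    }
}
\end{verbatim}

\begin{lemma}\label{lem:repair}
The function \texttt{repair} preserves the height invariant, and each edge it
admits increases $\Phi$ by at most $H$. If it returns \texttt{large}, then
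$\td(\Gh)>d$. If it returns \texttt{ok}, then $G=\Gh$ and the forest has height
less than $H$.
\end{lemma}
\begin{proof}
An edge $uv$ is admitted only when all heights are less than $H$, and $v$ then
becomes the last vertex of the order. For $y\ne v$, the subgraph induced by $y$
and the earlier vertices can only lose $v$, and it does not contain the new
edge. So the new subtree of $y$ is contained in $D(y)\setminus\{v\}$, and no
vertex other than $v$ gains height. The new height of $v$ is at most $H$.

Lifts respect the height bound by Lemma~\ref{lem:lift}, and a vertex is popped
only when it is not thin. With Lemma~\ref{lem:rebuild}, this gives the
invariant.

The two ways of returning \texttt{large} imply $\td(G)>d$ by
Lemmas~\ref{lem:separate} and~\ref{lem:height}, and $G$ is a subgraph of $\Gh$.
The claim about \texttt{ok} follows from the tests in the code.
\end{proof}

\subsection{Insert and delete}

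\begin{verbatim}
fn insert(u, v) {
    e = new waiting edge uv
    status = repair()
    return e
}

fn delete(e) {
    if e is waiting {
        remove e from the waiting list
    } else {
        Z = closure of the endpoints of e, by increasing height
        rebuild(Z, e)
    }
    status = repair()
}
\end{verbatim}
A deletion keeps an order that fits the old forest and removes an edge. Every
set $D(y)$ can only shrink, so no height increases.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Initialization creates $n$ one-vertex trees in time $n\,d^{O(1)}$ and sets the
status to \texttt{ok}. The answers are correct by Lemma~\ref{lem:repair}, and a
query takes $O(H)$ time.

In $q$ operations, at most $q$ edges are admitted. These are the only steps that
can increase $\Phi$, each by at most $H$. By Lemma~\ref{lem:lift}, there are at
most $q$ lifts, and therefore at most $3q$ rebuilds, all on small prefixes.
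These push $q\,d^{O(1)}$ vertices on the stack. Each call to \texttt{separate}
leads to a lift or ends an update, so there are at most $2q$ calls.

Whatever the random choices, we thus make $q\,d^{O(1)}$ requests and do
$q\,d^{O(1)}$ other work. Lemma~\ref{lem:phases} completes the proof.
\end{proof}

\section{Detecting long paths}\label{sec:path}

Dynamic programming over subsets of the boundaries would take time exponential
in $H$. We avoid this by counting weighted walks, which is a matrix problem, and
applying the algebraic method of Koutis~\cite{Koutis} and
Williams~\cite{Williams}. We use it in the form of the labelled walks of
Bj\"orklund et al.~\cite{BHKK}.

Let $k\ge2$. Take a variable $x_{uw}$ for each ordered pair of vertices adjacent
in $\Gh$, and a variable $y_{v,j}$ for each $v\in V$ and
$j\in[k]=\{1,\dots,k\}$. For $I\subseteq[k]$, put $y_I(v)=\sum_{j\in I}y_{v,j}$,
and define over $\F$
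\[
  f_I=\sum_{\text{walks }v_1,\dots,v_k}\
      \prod_{i=1}^{k-1}x_{v_iv_{i+1}}\prod_{i=1}^{k}y_I(v_i),
  \qquad
  f=\sum_{I\subseteq[k]}f_I .
\]
We recall the proof of the following known fact.

\begin{lemma}\label{lem:sieve}
The polynomial $f$ is nonzero if and only if $\Gh$ has a simple path on $k$
vertices.
\end{lemma}
\begin{proof}
Expanding the products gives a term for each walk and each map
$\ell\colon[k]\to[k]$. The term occurs once for each $I$ containing the image of
$\ell$, so in characteristic two only bijections remain. If a walk repeats a
vertex, exchange the labels at the lexicographically first pair of positions
that hold the same vertex. This pairs up equal terms, which cancel. Labelled
simple paths give distinct monomials.
\end{proof}

\begin{theorem}\label{thm:path}
Fix a constant $c$, and let $2\le k\le n$. There is a randomized data structure
that reports, after each edge insertion or deletion in an initially edgeless
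$n$-vertex graph, whether the graph has a simple path on $k$ vertices.
Initialization and $q$ updates take expected total time $(n+q)\,2^kk^{O(1)}$.
Positive answers are always correct, and all answers are correct with
probability at least $1-q/n^c$, even if updates depend on earlier answers.
\end{theorem}
\begin{proof}
Use Theorem~\ref{thm:main} with $d=k$. If the status is \texttt{large}, a
depth-first search forest has height greater than $k$, and we answer yes.
Otherwise $G=\Gh$, and we answer yes exactly when $f$ is nonzero at a random
point. The values $y_{v,j}\in\F$ are drawn at the start, and
$x_{uw},x_{wu}\in\F$ when $uw$ is inserted. They are independent of the
randomness used by the forest.

To maintain $f_I$, attach a matrix over the ring $\F[\zeta]/(\zeta^{k+1})$ with
\[
  M_{vv}=1,\qquad M_{uw}=\zeta\,x_{uw}\,y_I(w),\qquad
  M_{\top v}=\zeta\,y_I(v),\qquad M_{v\top}=1
\]
for all $v\in V$ and all ordered pairs $u,w$ adjacent in $G$, and zeros
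elsewhere. Every principal minor of $M_V$ has constant term $1$, so by
Lemma~\ref{lem:matrix} the pivots are invertible for every forest.

Let $W$ be the off-diagonal part of $M_V$. Signs do not matter in characteristic
two, so $M_V^{-1}=\sum_{j=0}^{k}W^j$. By Lemma~\ref{lem:matrix}(a), the
coefficient of $\zeta^k$ in $S(\top,\top)$ is the value of $f_I$ whenever
$G=\Gh$. There are $2^k$ matrices, a ring operation takes time $k^{O(1)}$, and
there are at most $3q$ rebuilds. Lemma~\ref{lem:matrix}(c) gives the time bound.

A positive answer is correct by Lemma~\ref{lem:sieve}. Until the first wrong
answer, the sequence of graphs is the one the user would produce when given
correct answers, and that sequence does not depend on $x$ and $y$. For each of
its graphs that has a path on $k$ vertices, $f$ is a nonzero polynomial of
degree $2k-1$. It vanishes with probability at most $(2k-1)/|\F|$. Taking
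$|\F|\ge2n^{c+1}$ and a union bound finishes the proof.
\end{proof}

The factor $2^k$ cannot be replaced by $2^{o(k)}$ unless the randomized
Exponential Time Hypothesis fails. Otherwise, inserting the edges of a graph
with $k=n$ would decide Hamiltonian Path in time $2^{o(n)}$~\cite{IPZ}.

\end{document}
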